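\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Generic nondegeneracy for five bodies]{Generic nondegeneracy of
planar \\ central configurations of five bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smale asked in 1971 whether the planar central configurations of the
Newtonian $n$-body problem are nondegenerate for almost all masses. We
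prove that this is so for five bodies: the masses admitting a degenerate
central configuration lie in an algebraic hypersurface. We follow the
complex variety of solutions along a curve on which the masses vary while
one isotropic coordinate of every body is frozen, and show by a degree
argument that this curve reaches a restricted problem. The question
remains open for six or more bodies.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In his topological study of the planar $n$-body problem Smale
\cite{sm:top} described the central configurations, those which can rotate
rigidly, as the critical points of a function on the space of shapes. He
asked whether this is a Morse function for almost all masses
\cite{sm:prob}. Some masses have to be excluded, since Palmore found
degenerate central configurations of four bodies. Palmore also announced a
positive answer \cite{pal:1,pal:2}, but to our knowledge no proof has
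appeared; see Albouy \cite{al:pal} for a discussion of other claims in
these announcements.

Much more is known about the weaker property of finiteness, the subject of
Smale's sixth problem \cite{sm:next}. It was proved by Hampton-Moeckel
\cite{hm} for four bodies and by Albouy-Kaloshin \cite{ak} for five bodies
with generic masses. Recent preprints treat five bodies with arbitrary
positive masses \cite{ct,ll:five,tomar}, and Liu-Liu \cite{ll:gen} treat
any number of bodies with generic masses. These results do not answer the
question of 1971, because an isolated critical point may be degenerate.
Nondegeneracy is known for collinear configurations, by an argument of
Conley published in Pacella \cite{pacella}, and it can be certified by
computer for particular masses, as in Moczurad-Zgliczy\'nski \cite{mz}.
This gives open sets of good masses. It says nothing about branches of
solutions which become real only for other masses.

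In this paper we answer Smale's question for five bodies. We show in
Theorem \ref{main} that {\em outside an algebraic hypersurface in the space
of masses, every planar central configuration of five bodies is
nondegenerate}. We do not settle the case of six or more bodies. The proof
uses no computer calculation. Reality has to enter at some point, since the
corresponding statement for complex solutions already fails for three
bodies (Example \ref{flat}).

It suffices to find one nondegenerate point on each relevant component of
the complex variety of pairs consisting of masses and a central
configuration. Points at which a mass vanishes are natural candidates, as
in the continuation method of Xia \cite{xia}. The difficulty is to show
that an arbitrary component contains such a point, because the other bodies
may degenerate as a mass tends to zero. We use the isotropic coordinates
$(z,w)$ of Albouy-Kaloshin. A component has dimension four, while the
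shapes of five points $z_i$ form a space of dimension three. So there is a
curve of solutions on which the $z_i$ are constant. At the ends of this
curve only the $w_i$ can form clusters, and these are simple enough to be
classified. A monomial function on the curve then forces an end at which
one body, or one pair of bodies, becomes massless. The balancing of
dominant forces in a cluster is the basic technique of \cite{ak}, and its
expression through valuations follows \cite{hm,jl,ll:gen}. In those papers
the masses are constant along the curve.

\section{The variety of central configurations}

This section contains the statement of the result and the algebraic setting
for its proof.

\begin{definition} {\rm (Central configurations)} For masses $m_i>0$ and
distinct points $z_1,\ldots,z_n\in\C$ write $z_{ij}=z_i-z_j$ and
$$ U=\sum_{i<j} m_im_j|z_{ij}|^{-1},\qquad I=\sum_{i<j}m_im_j|z_{ij}|^2 .$$
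The function $U\sqrt I$ descends to the {\em shape space} of configurations
modulo orientation-preserving similarities. Its critical points are the
{\em central configurations}.
\end{definition}

\begin{theorem} \label{main} {\rm (Generic nondegeneracy)} Let $n\le 5$.
There is a nonzero polynomial in $m_1,\ldots,m_n$ such that $U\sqrt I$ is a
Morse function on the shape space for all positive masses at which the
polynomial does not vanish.
\end{theorem}

\noindent The proof is completed in Section \ref{global}.

\begin{corollary} For generic positive masses there are at least $132$
planar central configurations of five bodies.
\end{corollary}

\begin{proof} This is the count of Palmore \cite{pal:1}, which requires
nondegeneracy; see also \cite{mo:lect}. The shape space has Poincar\'e
polynomial $1+9t+26t^2+24t^3$, and there are $60$ collinear critical
points, all of index three. The Morse inequalities give at least
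$60+2(60-24)$ critical points.
\end{proof}

\subsection{Complex solutions}

\begin{definition} {\rm (Complex central configurations)} A {\em
configuration} is a datum $x=(z_i,w_i,r_{ij})$ with $r_{ij}=r_{ji}$ and
$r_{ij}^2=z_{ij}w_{ij}\ne0$ for $i\neq j$. Let $X_n$ be the variety of
configurations modulo translations and the {\em rescalings}
$(z,w,r)\mapsto(\alpha z,\beta w,\gamma r)$ with $\gamma^2=\alpha\beta\ne0$.
It is identified with the slice $z_1=w_1=0$, $z_2=w_2=r_{12}=1$. Put
$$ u_{ij}=r_{ij}^{-3},\qquad Z_{ij}=u_{ij}z_{ij},\qquad
W_{ij}=u_{ij}w_{ij}. $$
Let $\CC_n\subset X_n\times\P^{n-1}$ be the closed set of pairs $(x,m)$ for
which there exist $\lambda,a,b$ such that for all $i$
\begin{equation} \label{cc}
\sum_{j\ne i}m_jZ_{ij}=p_i:=\lambda z_i+a,\qquad
\sum_{j\ne i}m_jW_{ij}=q_i:=\lambda w_i+b .
\end{equation}
We call these the {\em $Z$-equation} and {\em $W$-equation} of body $i$. A
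point is {\em physical} if it has a representative with $m_i>0$,
$r_{ij}>0$ and $w_i$ the complex conjugate of $z_i$. A {\em family} is an
irreducible closed subset of $\CC_n$ of dimension at least $n-1$ on which
no mass vanishes identically.
\end{definition}

The physical points are the central configurations, and have $\lambda>0$.
The {\em $z$-shape} of $x$ is $(z_1,\ldots,z_n)$ modulo affine maps. We write
$$M=\sum m_i,\qquad D=\sum m_iz_i,\qquad D'=\sum m_iw_i .$$
For a set $B$ of bodies, the {\em outer forces} at $i\in B$ are
\begin{equation} \label{outer}
\begin{split}
P_i&=p_i-\sum_{j\notin B}m_jZ_{ij}=\sum_{j\in B-\{i\}}m_jZ_{ij},\\
Q_i&=q_i-\sum_{j\notin B}m_jW_{ij}=\sum_{j\in B-\{i\}}m_jW_{ij}.
\end{split}
\end{equation}

\begin{lemma} {\rm (Force and torque identities)} On $\CC_n$ one has
\begin{gather}
\label{sum} \sum_{i\in B}m_iP_i=\sum_{i\in B}m_iQ_i
=\sum_{i\in B}m_i(z_iQ_i-w_iP_i)=0,\\
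\label{torque} \sum_{i\in B,\,j\notin B}m_im_j(p_iW_{ij}-q_iZ_{ij})
=\sum_{i\in B,\,j\notin B}m_im_j(p_jW_{ij}-q_jZ_{ij})=0,\\
\label{la} \sum_{l\ne i,j}m_l(u_{il}-u_{jl})(z_{ij}w_{il}-w_{ij}z_{il})=0 .
\end{gather}
If $(M,D,D')\ne0$, there is a unique $\kappa$ with
$(\lambda,a,b)=\kappa(M,-D,-D')$, and \eqref{cc} becomes
\begin{equation} \label{pair}
E_i:=\sum_{j\ne i}m_j\psi_{ij}\,(z_{ij},w_{ij})=0,\qquad
\psi_{ij}:=u_{ij}-\kappa .
\end{equation}
\end{lemma}

\begin{proof} The identities \eqref{sum} follow from the antisymmetry of
$Z,W$ and from $z_{ij}W_{ij}=w_{ij}Z_{ij}$. For the same reasons the two
brackets in \eqref{torque} are equal and antisymmetric, and
$\sum_jm_j(p_iW_{ij}-q_iZ_{ij})=0$ by \eqref{cc}. The classical
Laura-Andoyer equation \eqref{la} is $z_{ij}(q_i-q_j)=w_{ij}(p_i-p_j)$.
When $B$ is the set of all bodies, \eqref{sum} says that $(\lambda,a,b)$
and $(M,-D,-D')$ are parallel.
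\end{proof}

\begin{definition} {\rm (Nondegenerate points)} Suppose that
$M\lambda\ne0$. Rescale so that $\kappa=1$, and consider $E=(E_i)$, with
$\psi_{ij}=u_{ij}-1$, as a function of positions and masses. The point is
{\em nondegenerate} if $\partial E/\partial(z,w)$ has rank $2n-3$, so that
its kernel is spanned by the translations and the rotation $(z,-w)$.
\end{definition}

Nondegeneracy is a Zariski open condition. The equations $m_iE_i=0$ are the
critical point equations of $\sum m_im_j(r_{ij}^{-1}+r_{ij}^2/2)$, so at a
physical point the condition agrees with nondegeneracy for $U\sqrt I$. If
at least two masses are nonzero, the vanishing of total force and torque
gives three independent relations among the $2n$ components of $E$. In that
case $\CC_n\to\P^{n-1}$ is \'etale at a nondegenerate point.

\begin{lemma} \label{sard} {\rm (Transversality criterion)} Let
$V\subset\CC_n$ be irreducible and dominate $\P^{n-1}$. If
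$\partial E/\partial(z,w,m)$ has rank at least $2n-3$ at some point of $V$
with $M\lambda\neq0$, then the general point of $V$ is nondegenerate.
\end{lemma}

\begin{proof} Near the general point of $V$, the set $\CC_n$ is cut out
transversally by $2n-3$ equations. A point of this smooth locus is
degenerate exactly when it is critical for the projection to the masses.
Now apply Sard's theorem.
\end{proof}

\subsection{Test points}

Valuations will be written multiplicatively, and are trivial on $\C$. An
element $t$ is {\em integral} if $|t|\le1$, and $\bar t$ then denotes its
residue. We write $o(c)$ for an element of value less than $c$, and
$s\approx t$ if $|s-t|<|t|$. Fractional powers stand for some choice of
root, which may vary from term to term.

\begin{definition} {\rm (Test points)} Given data
$(z_j,w_j,m_j),\lambda,a,b$, a {\em test point} is a further body
$0$, with position $(z,w)$ and distances $r_{0j}\ne0$, which satisfies its
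$Z$-equation and $W$-equation. It is {\em nondegenerate} if the Jacobian of
these two equations in $(z,w)$ is invertible.
\end{definition}

A massless body is a test point of the others. Since the derivative of $E$
is then block triangular, the whole solution is nondegenerate if the other
bodies form a nondegenerate solution and the test point is nondegenerate.

\begin{lemma} \label{escape} {\rm (Test points avoid massive bodies)}
Suppose that the data are integral in a valued field, with distinct
residues $\bar z_j$. Let $l$ be a body with $|m_l|=1$ such that
$|\lambda z_l+a|=1$ or $\lambda=a=0$. Suppose that for every $j$, either
$w_j=w_l$ or $\bar w_j$ differs from all the other $\bar w_i$. Then no test
point has $|z-z_l|<1$.
\end{lemma}

\begin{proof} Suppose that $\epsilon=|z-z_l|<1$. If $|w|>1$, then
$m_lZ_{0l}$ is the only largest force in the $Z$-equation, so
$|Z_{0l}|=|\lambda z+a|=1$. Then $|W_{0l}|=|w|/\epsilon$ exceeds all other
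terms of the $W$-equation, which is impossible. If $|w|\le1$, then
$|W_{0l}|\ge\epsilon^{-3/2}$, so $|m_jW_{0j}|\ge|W_{0l}|$ for some $j\ne l$.
This gives $|w-w_j|<|w-w_l|$, so $\bar w$ equals $\bar w_j$ and no other
$\bar w_i$. Now $|m_jZ_{0j}|>\epsilon^{-3/2}>|Z_{0l}|$, and $m_jZ_{0j}$
exceeds all other terms of the $Z$-equation.
\end{proof}

\begin{corollary} \label{finite} {\rm (Finiteness of test points)} Consider
data over an algebraically closed field $k$, consisting of at least two
bodies with nonzero masses and distinct $z_j$. Suppose that the $w_j$ are
distinct, or that all but one are equal. Then every test point over an
extension of $k$ has $z\in k$. The same holds if $\lambda=a=0$ and $b$ is
an algebraic function of $z$ which is finite at the $z_j$. If the $w_j$
are distinct and $b \in k$, there are finitely many test points.
\end{corollary}

\begin{proof} Some body $l$ satisfies the hypotheses of Lemma
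\ref{escape}. If $z\notin k$, there is a valuation trivial on $k$ with
$|z-z_l|<1$. The last claim follows by exchanging $z$ and $w$.
\end{proof}

\section{Three and four bodies} \label{small}

We now describe the families with fewer than five bodies. A configuration
is {\em collinear} if it has a representative with $w=z$. Then
$r_{ij}=\epsilon_{ij}z_{ij}$ for signs $\epsilon_{ij}=-\epsilon_{ji}$. A
triple is {\em cyclic} if $\epsilon_{ij}=\epsilon_{jl}=\epsilon_{li}$, and a
body $l$ is {\em mixed} if $\epsilon_{jl}$ takes both values. Among four
bodies, at least one is mixed. There are at most two cyclic triples, so at
least one body lies in at most one of them.

\begin{example} \label{corner} {\rm (Corners)} A {\em corner} is a
collinear point of $\CC_n$ with only one nonzero mass, say $m_1$.
Normalizing $z_1=0$ and $\kappa=1$, a corner with given signs is any choice
of distinct points with $z_j^3=\epsilon_{j1}$. These are simple roots, so
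the collinear locus of $\CC_n$ is \'etale over $\P^{n-1}$ at a corner.
\end{example}

\begin{example} \label{flat} {\rm (Lagrange triangles)} A {\em Lagrange
triangle} is a point of $X_3$ with $u_{12}=u_{13}=u_{23}$. There are
finitely many. Each is a solution for all masses, and so defines a {\em
Lagrange plane} in $\CC_3$. A Lagrange triangle is {\em flat} if it is
collinear. This happens exactly when $z_3=w_3=e^{\pm i\pi/3}$ in the
standard slice, and the triple is then cyclic. A flat triangle is
degenerate for all masses, since a transverse displacement does not change
the distances to first order. For a non-flat triangle the distances are
local coordinates, so it is nondegenerate when $m_1m_2m_3M\neq0$.
\end{example}

\begin{proposition} \label{three} {\rm (Three bodies)}
\begin{enumerate}
\item[(a)] A point of $\CC_3$ with nonzero masses is collinear or a
Lagrange triangle. In particular $x$ is algebraic over its $z$-shape.
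\item[(b)] Every family has dimension two. It is either a Lagrange plane or
an {\em Euler surface}, that is, the unique family dominating the collinear
shapes with given signs. At its general point $M,\lambda,p_j,q_j$ are
nonzero, and this point is nondegenerate unless it is a flat Lagrange
triangle.
\item[(c)] Let the masses be nonzero. If $\lambda=a=0$, then
$m=[Z_{23}:Z_{31}:Z_{12}]$. Only finitely many points satisfy
$\lambda=M=aD=0$.
\end{enumerate}
\end{proposition}

\begin{proof} Part (a) follows from \eqref{la}. For a collinear
configuration, \eqref{cc} is a single linear condition on the masses, which
is trivial only for a flat Lagrange triangle. This gives the list of
families. An Euler surface has a corner at each body which is not a
Lagrange triangle: take $z_3=-z_2$ in Example \ref{corner} if the triple is
cyclic. The corners show that $M,\lambda,p_j,q_j$ do not vanish
identically, and that the general point is nondegenerate along the line.
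In the transverse direction the derivative of $E$ is the operator
\begin{equation} \label{lap}
(L\eta)_i=\sum_{j\neq i} m_j\psi_{ij}(\eta_i-\eta_j).
\end{equation}
It annihilates $1$ and $z$, and is nonzero away from Lagrange triangles.
This proves (b).

The formula in (c) gives the kernel of the matrix $(Z_{ij})$. If instead
$M=D=0$, then $m=[z_{23}:z_{31}:z_{12}]$. So in both cases $x$ determines
$m$, and it remains to treat collinear $x$. If $a=0$, the condition $M=0$
reads $Z_{12}+Z_{23}+Z_{31}=0$. If $D=0$, the same equation results from
$\sum_{i<j} m_im_j/r_{ij}=\sum m_iz_ip_i=aD=0$. Since $Z_{ij}=\pm z_{ij}^{-2}$, it
has finitely many solutions.
\end{proof}

Fix two bodies in the standard slice. We call the positions of a third
body which complete a Lagrange triangle {\em Lagrange points}. They are the
points $(z,w)$ for which $zw$ and $(1-z)(1-w)$ are cube roots of unity. The
four with $z,w\in\{e^{\pm i\pi/3}\}$ are {\em special}, and include the two
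flat ones. They account for three of the nine pairs of cube roots, so there
are twelve non-special points.

\begin{lemma} \label{special} Distinct Lagrange points with a common
coordinate are both special.
\end{lemma}

\begin{proof} Let the points be $(z,w)$ and $(z,w')$. Then $w'=\eta w$ and
$1-w'=\eta'(1-w)$, where $\eta,\eta'$ are the two primitive cube roots of
unity. Solving for $w$ shows that $w$ and $1-w$ have modulus one. The same
is then true of $z,1-z,w'$ and $1-w'$.
\end{proof}

The Cayley-Menger determinant $\CM$ is a cubic form in the
$s_{ij}=r_{ij}^2$, with integer coefficients, which vanishes on $X_4$. It
equals $4$ if all $s_{ij}=1$, and $-2s_{12}s_{13}s_{23}$ if all $s_{j4}=0$.
It is quadratic in $s_{14}$ with leading coefficient $-2s_{23}$.

\begin{lemma} \label{cm} The map $[u_{ij}]:X_4\to\P^5$ has finite fibers.
Its image lies in a hypersurface $\Pi=0$ such that $\Pi(1,\ldots,1)\ne0$ and
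$\Pi(\theta_i\theta_j)$ is not identically zero in
$\theta_1,\ldots,\theta_4$.
\end{lemma}

\begin{proof} The distances determine a configuration up to congruence.
Let $\Pi$ be the product of $\CM(u_{ij}^{-2/3})$ over all choices of cube
roots, multiplied by a monomial to clear denominators. At $u=(1,\ldots,1)$
every factor is congruent to $4$ modulo the prime $1-e^{2\pi i/3}$. For
$u_{ij}=\theta_i\theta_j$ every factor has a nonzero limit as
$\theta_4\to\infty$.
\end{proof}

For four non-collinear bodies let $\Delta$ be their affine dependency, so
that $\sum\Delta_i(1,z_i,w_i)=0$. For a Lagrange triangle $\tau$ let
$R_\tau\subset\CC_4$ be the closure of the set of solutions obtained by
placing body $4$ in general position and putting $m_4=0$ and
$m_j=\Delta_j/\psi_{j4}$ for $j\le3$. The surface $R_\tau$ is irreducible,
because the three functions $z_{j4}w_{j4}$ are independent modulo squares.

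\begin{lemma} \label{test3} {\rm (Test points of three bodies)}
\begin{enumerate}
\item[(a)] Let $\tau$ be a non-flat Lagrange triangle with general masses.
Then all its test points are nondegenerate and belong to $R_\tau$.
\item[(b)] At the general point of an Euler surface, every test point on
the line of the three bodies has $\sum_j m_j\psi_{0j}\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof} (a) The test point equations are linear in the masses, with
coefficient vectors $\psi_{0j}(z_{0j},w_{0j})$. These span the plane unless
two of the $\psi_{0j}$ vanish, or one vanishes and the point lies on the
opposite side of the triangle. This excludes finitely many positions. By
Lemma \ref{cm} the three vectors never all vanish, so these positions are
not test points for general masses. The claim follows from Sard's theorem.

(b) Let $\Delta=(z_{23},z_{31},z_{12})$. By \eqref{pair} we have
$m_im_j\psi_{ij}=\nu\Delta_i\Delta_j$ with $\nu\neq0$, so the shape and
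$\kappa$ determine the masses. If the sum vanishes, then $(m_j\psi_{0j})_j$
is a multiple of $\Delta$. Hence
$\psi_{01}\psi_{23}=\psi_{02}\psi_{13}=\psi_{03}\psi_{12}$, which means that
the three points $(u_{ij}+u_{kl},\,u_{ij}u_{kl})$, with
$\{i,j,k,l\}=\{0,1,2,3\}$, lie on a line of slope $\kappa$. They do not all
coincide, since $u_{12},u_{13},u_{23}$ are distinct. Their collinearity is
a nontrivial condition on the shape of the four bodies. Indeed, if a mixed
body $l$ tends to infinity, the leading coefficient of the determinant
expressing it is $\pm\det(1,u_{ij},\epsilon_{kl}u_{ij})$, which is not
identically zero. Thus the test point, and then $\kappa$ and the masses, are
algebraic over the shape of the triple. This is impossible on a surface.
\end{proof}

For four bodies introduce the antisymmetric matrices $A=(Z_{ij})$ and
$J=(z_{ij})$. The image of $J$ is spanned by $1$ and $z$. If $A-tJ$ is
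singular for all $t$, expanding its Pfaffian gives
\begin{equation} \label{pf}
\sum z_{ij}z_{kl}\,u_{ij}u_{kl}=0,\qquad
\sum z_{ij}z_{kl}\,(u_{ij}+u_{kl})=0,
\end{equation}
where $(ij,kl)$ runs over $(12,34),(31,24),(23,14)$.

\begin{proposition} \label{four} {\rm (Four bodies)} Every family
$Y\subset\CC_4$ has dimension three. Up to relabelling it contains a {\em
base point} $x_*$ of the following kind, at which $M\lambda\ne0$ and
$Y\to\P^3$ is \'etale.
\begin{enumerate}
\item[(a)] If $Y$ is collinear, $x_*$ is a corner in which no triple
containing the massive body is a Lagrange triangle.
\item[(b)] Otherwise $m_3=m_4=0$, the ratio $m_1:m_2$ is general, body $3$
is at a non-flat Lagrange point and body $4$ is at a non-special one. This
point is nondegenerate.
\end{enumerate}
\end{proposition}

\begin{proof} (a) Fix the signs. Over each point of the irreducible surface
of collinear shapes, the admissible masses form the space
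$A^{-1}(\operatorname{im}J)$, of dimension at least two. Dimension four
would make $A$ a multiple of $J$, contrary to Lemma \ref{cm}. Dimension
three implies \eqref{pf}, and we claim that only finitely many collinear
shapes satisfy these equations. The first one fixes the cross-ratio up to
finitely many choices. Along a curve of solutions we could therefore send a
mixed body, say $4$, to infinity while the others remain distinct. In the
limit
$$\epsilon_{34}Z_{12}+\epsilon_{24}Z_{31}+\epsilon_{14}Z_{23}=0
=Z_{12}+Z_{31}+Z_{23},$$
so that some $Z_{ij}$ vanishes, which is absurd. Hence there is exactly one
family with the given signs. It has dimension three, and by Example
\ref{corner} it contains all corners. Choose the massive body in at most
one cyclic triple, and put the other two members of that triple at
opposite points.

(b) Consider the general point of $Y$. If $m$ is proportional to $\Delta$,
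then \eqref{la} gives $u_{12}+u_{34}=u_{13}+u_{24}=u_{14}+u_{23}$. These
equations define a $\P^3$ containing $(1,\ldots,1)$, so $\dim Y\le2$ by
Lemma \ref{cm}. Therefore $(M,D,D')\ne0$. By \eqref{pair}, the symmetric
matrix with off-diagonal entries $m_im_j\psi_{ij}$ and zero row sums
annihilates $1,z,w$. It is nonzero by Lemma \ref{cm}. We obtain Dziobek's
equations \cite{dz,mo:dz}
$$ u_{ij}=\kappa+\theta_i\theta_j,\qquad [\theta_i]=[\Delta_i/m_i].$$
At most one $\Delta_i$ vanishes. If $\Delta_4=0$, then bodies $1,2,3$ are
collinear and $u_{14}=u_{24}=u_{34}=\kappa$. This confines $x$ to a curve,
and $x$ determines $m_1:m_2:m_3$, so again $\dim Y\le2$. Thus all
$\theta_i$ are nonzero. The equation $\Pi(\kappa+\theta_i\theta_j)=0$ shows
that $\kappa$ is integral over $\C[\theta]$, so $[\theta]$ determines the
point up to finitely many choices. Hence $\dim Y=3$, the $\theta_i$ are
independent, and $\kappa\ne0$ by Lemma \ref{cm}.

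The norm of $\kappa$ is a nonzero form of positive degree in $\theta$, so
it involves some variable, say $\theta_4$. There is then a valuation
trivial on $\C(\theta_1,\theta_2,\theta_3)$ with $|\theta_4|>1$ and
$|\kappa|>1$. After rescaling,
$$u_{12}\approx u_{13}\approx u_{23}\approx1,\qquad u_{j4}=1+t\theta_j,
\qquad t=\theta_4/\kappa.$$
The cases $|t|<1$, $|t|>1$ and $|1+t\theta_j|<1$ are excluded in turn by
the three properties of $\CM$ listed above; in the last case only one
$s_{j4}$ is large. So all distances are units. The point specializes to a
point of $Y$ with $m_4=0$, in which $1,2,3$ form a Lagrange triangle $\tau$
and $[\psi_{j4}]=[\theta_j]$ is general. Thus $R_\tau\subset Y$.

A line through body $1$ or body $2$ contains at most six Lagrange points.
So the lines joining these bodies to body $3$ contain at most eleven, and
there is a non-special point on neither line. By Lemma \ref{special} we
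may place body $4$ there. At this position $\Delta_1\Delta_2\ne0$, the
functions $\psi_{14},\psi_{24}$ are local coordinates, and $\psi_{34}\ne0$
by Lemma \ref{cm}. Hence $R_\tau$ contains this configuration with
$m_3=m_4=0$ and any ratio $m_1:m_2$. If $\tau$ is flat, take a component of
$Y\cap\{m_3=0\}$ through such a point. By Corollary \ref{finite} and
Proposition \ref{three} it dominates the Lagrange plane of the non-flat
triangle $\tau'$ formed by $1,2,4$. By Lemma \ref{test3} it equals
$R_{\tau'}$, and we repeat the construction with $\tau'$. Finally a
non-flat Lagrange point is a nondegenerate test point of two bodies, since
its two distances are local coordinates.
\end{proof}

\begin{lemma} \label{neutral} Consider the points of $\CC_4$ with nonzero
masses and $\lambda=a=M=D=0$. Their $z$-shapes and masses form a set of
dimension at most one.
\end{lemma}

\begin{proof} We have $Am=Jm=0$, so \eqref{pf} holds. Its first equation is
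$\sum(z_{ij}z_{kl})^{-1/2}(w_{ij}w_{kl})^{-3/2}=0$, while
$\sum w_{ij}w_{kl}=0$. So if the three products $z_{ij}z_{kl}$ have the same
value for some valuation, then so do the three products $w_{ij}w_{kl}$. In
particular the cross-ratio of $w$ is algebraic over the $z$-shape. The
shapes with a fixed cross-ratio are given by $w_i=1/(y_i-t)$ with $y$
fixed. The six functions $((y_i-t)(y_j-t))^{3/2}$ of $t$ are linearly
independent, having different branch points. By the second equation, $x$ is
algebraic over the $z$-shape.

Work at the generic point of a component. For fixed $x$ the admissible
masses form a linear subspace of $\ker A$. If it has dimension two, it
contains for each $l$ a vector whose only zero entry is $m_l$. By
Proposition \ref{three}(c) every triple then has constant shape, and we are
done. Otherwise $m$ is algebraic over the $z$-shape, and it remains to show
that this shape is not generic. If it were, there would be a valuation
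trivial on the shape of $z_1,z_2,z_3$ with $|z_4|>1$. Since the
$w_{ij}w_{kl}$ have equal values, either all $|w_{ij}|$ are equal, or three
bodies have equal $|w_{ij}|$ and the fourth is farther away. This fourth
body cannot be $1$, since $u_{23}$ would then dominate the second equation
in \eqref{pf}. Likewise it is not $2$ or $3$. From $D=0$ we get
$|m_4|<\max|m_j|$. Hence bodies $1,2,3$ specialize to a point of $\CC_3$
with $\lambda=a=M=0$ and generic shape, contrary to Proposition
\ref{three}(c).
\end{proof}

\section{Families containing a massless body}

Throughout this section $V\subset\CC_5$ is a family of dimension four whose
general point is not collinear.

\begin{theorem} \label{massless} If some mass vanishes at some point of
$V$, then $V$ contains a nondegenerate point.
\end{theorem}

\noindent We need two lemmas.

\begin{lemma} \label{divisor} After body $i$ is forgotten, every component
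$V'$ of $V\cap\{m_i=0\}$ dominates a family in $\CC_4$.
\end{lemma}

\begin{proof} We have $\dim V'=3$. Suppose that exactly $s$ masses are not
identically zero on $V'$. If $s\ge2$, then $\dim V'\le s-1$ by Corollary
\ref{finite} and Section \ref{small}, and the claim follows. Suppose that
only $m_1$ is nonzero, and normalize $z_1=w_1=0$, $\kappa=1$. Then
$w_j=\omega_j/z_j$ on $V'$ with $\omega_j^3=1$, so the $z$-shape is
generic. By \eqref{pair}, the antisymmetric matrix
$K_{jl}=\psi_{jl}(z_jw_l-z_lw_j)$, $2\le j,l\le5$, annihilates
$(m_2,\ldots,m_5)$. Its Pfaffian therefore vanishes on $V$, and hence on
$V'$. But on $V'$ each $K_{jl}$ depends only on $z_j/z_l$ and has a pole at
$z_j=z_l$. So $K_{23}K_{45}$ is the only unbounded term of the Pfaffian as
$z_2\to z_3$, a contradiction.
\end{proof}

Let $V'$ be such a component with $i=5$, let $Y$ be the family it
dominates, and let $x_*$ be the base point of $Y$. Choose a Zariski
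neighborhood $Y^\circ$ of $x_*$ which is \'etale over $\P^3$, on which
$M\lambda\ne0$, and in which the divisor $Y_l=\{m_l=0\}$ is irreducible for
each body $l$ that is massless at $x_*$. At the general point of $Y_l$ the
three massive bodies are general in an Euler surface if $Y$ is collinear,
and in a non-flat Lagrange plane otherwise. Let
$\Gamma\subset Y^\circ\times\P^1\times\P^1$ be the closure of the image of
$V'$, where the last two factors record $(z_5,w_5)$. It surjects onto
$Y^\circ$.

\begin{lemma} \label{attach} Either $V'$ has a point over the general
point of some $Y_l$, or at every point of $\Gamma$ over $x_*$ body $5$ has
a coordinate in common with each body that is massless at $x_*$.
\end{lemma}

\begin{proof} Call $z$ {\em ordinary} if
$z\notin\{z_1,\ldots,z_4,\infty\}$, and similarly for $w$. A point of
$\Gamma$ with two ordinary coordinates is a test point, and comes from a
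point of $V'$. Suppose that only $w$ is ordinary. The $Z$-equation excludes
$z=\infty$. If $z=z_j$, then $m_jW_{5j}$ stays bounded as we approach the
point, so $m_jZ_{5j}\to0$ and the $Z$-equation holds without this term. It
is a nontrivial condition on $w$ if some other mass is nonzero. With
Corollary \ref{finite}, this shows that the fibers of $\Gamma$ are finite
wherever two masses are nonzero. The finitely many other fibers have
dimension at most one. Consequently every component of
$\Gamma\cap\{m_l=0\}$, being a surface, dominates $Y_l$.

Over the general point of $Y_l$, Lemma \ref{escape} gives $z\ne z_j$ and
$w\ne w_j$ for $j\ne l$. If $z=\infty$, the $Z$-equation forces $w$ to be
one of the $w_j$, so $w=w_l$; the case $w=\infty$ is symmetric. Thus on
each component either both coordinates are generically ordinary, or $z=z_l$,
or $w=w_l$. A point over $x_*$ lies on such a component for every $l$.
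\end{proof}

\begin{proof}[Proof of Theorem \ref{massless}] Suppose first that $Y$ is
not collinear. In the first alternative of Lemma \ref{attach} we have two
test points of a non-flat Lagrange triangle with general masses. This is a
nondegenerate point by Lemma \ref{test3}(a). In the second alternative,
choose a valuation of $\C(V')$ centered at a point of $\Gamma$ over $x_*$.
The limit of body $5$ is $(z_3,w_4)$ or $(z_4,w_3)$; we treat the former,
the latter being symmetric. By Lemma \ref{special} it is not a Lagrange
point. As $m_1:m_2$ is general, both components of
$\sum_{j=1,2}m_j\psi_{5j}(z_{5j},w_{5j})$ are units. Put
$\alpha=m_3W_{53}$ and $\beta=m_4Z_{54}$. Since $|m_3Z_{53}|<|\alpha|$ and
$|m_4W_{54}|<|\beta|$, the equations of body $5$ show that $\alpha$ and
$\beta$ are units. The Jacobian of its $W$-equation and $Z$-equation with
respect to $z_{53}\,\partial/\partial z_5$ and
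$w_{54}\,\partial/\partial w_5$ has residue
$-\frac32\operatorname{diag}(\bar\alpha,\bar\beta)$. So body $5$ is a
nondegenerate test point at the general point of $V'$. The general point of
$Y$ is nondegenerate because $x_*$ is.

Now suppose that $Y$ is collinear. A point cannot have a coordinate in
common with each of three bodies, so the first alternative holds. We obtain
a point of $V$ consisting of a general Euler triple and two test points $l$
and $5$, with $l$ on the line of the triple. If body $5$ were also on the
line, then by Lemma \ref{test3}(b) the operator \eqref{lap} of all five
bodies would have a kernel of dimension two. Its kernel always contains
$1,z,w$, so all nearby points of $V$ would be collinear. Hence body $5$ is
off the line. A component of $V\cap\{m_l=0\}$ through this point dominates
a non-collinear family, and the first case applies.
\end{proof}

\section{Local structure of degenerations with fixed $z$-shape}

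In this section we classify the ways in which five bodies can degenerate
while the $z_i$ stay constant. Let $k\supset\C$ be algebraically closed.
Consider a point of $\CC_5$ over an algebraically closed valued extension
of $k$ whose valuation is trivial on $k$ and has residue field $k$. We
assume that $z_i\in k$, that $m_i,M,\lambda$ are nonzero, and that
$\max|m_i|=1$.

\begin{definition} {\rm (Heavy and light bodies)} Body $i$ is {\em heavy}
if $|m_i|=1$, and {\em light} otherwise. Let $S$ be the set of heavy
bodies. Let $k_S\subset k$ be the algebraic closure of the field generated
over $\C$ by their $z$-shape and the ratios of their residual masses, and
let $\dim k_S$ be its transcendence degree. Put
$\rho_{ij}=|r_{ij}|^{-1}=|w_{ij}|^{-1/2}$, so that
$$|Z_{ij}|=\rho_{ij}^3,\qquad |W_{ij}|=\rho_{ij},\qquad
\rho_{il}\ge\min(\rho_{ij},\rho_{jl}).$$
The {\em size} of the point is the following quantity, which is invariant
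under rescaling:
$$ g=|\lambda|^{10}\,|M|^4\prod_{i<j}\rho_{ij}^{-3}\prod_i|m_i|^{-14/5}. $$
\end{definition}

\begin{theorem} \label{local} {\rm (Classification of degenerations)} If
all bodies are heavy, then $g\le1$. Suppose that some body is light, and
that
\begin{equation} \label{trdeg}
\text{the $z$-shape has transcendence degree at least $3-\dim k_S$ over
$k_S$.}
\end{equation}
Then one of the following holds, after relabelling and rescaling.
\begin{enumerate}
\item[(i)] $g<1$.
\item[(ii)] All $\rho_{ij}=1$, so the point specializes to a point of
$\CC_5(k)$.
\item[(iii)] {\rm (Light pair)} The heavy bodies are $1,2,3$, and they
specialize to the generic point of a family. We have $\rho_{45}>1$ and all
other $\rho_{ij}=1$. With the heavy bodies in the standard slice,
$\bar w_4=\bar w_5$ is transcendental over $k_S$. The outer forces of
$\{4,5\}$ satisfy $|Q_4|,|Q_5|<1$.
\end{enumerate}
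\end{theorem}

The proof occupies the rest of the section, and is divided according to the
number of heavy bodies. To exclude a case we exhibit algebraic relations
among the $z_i$ which violate \eqref{trdeg}. The relations are nontrivial
for one reason: if $e$ is odd, the $z_j$ are distinct and some $c_j\ne0$,
then $\sum c_j(z-z_j)^{-e/2}$ is not a rational function of $z$.

\subsection{Balancing in a group of bodies}

Let $B$ be a set of bodies with outer forces \eqref{outer}, and let
$\mu=\max_{i\in B}|m_i|$. Its {\em top} is the set $T$ of bodies with
$|m_i|=\mu$. If $|T|\ge2$, put $\rho_i=\max_{j\in T-\{i\}}\rho_{ij}$ for
$i\in T$.

\begin{lemma} \label{top} {\rm (Discarding lighter bodies)} Let $H,F>0$ and
$i\in T$. If $T=\{i\}$ and $|P_l|\le H$, $|Q_l|\le F$ on $B$, then
$|P_i|<H$ and $|Q_i|<F$. If $|T|\ge2$, and these bounds hold for $l=i$ and
for all $l\in B$ with $\rho_{il}>\rho_i$, then
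\begin{equation} \label{approx}
\begin{split}
P_i&=\sum_{j\in T-\{i\}}m_jZ_{ij}+o(\max(H,\mu\rho_i^3)),\\
Q_i&=\sum_{j\in T-\{i\}}m_jW_{ij}+o(\max(F,\mu\rho_i)).
\end{split}
\end{equation}
\end{lemma}

\begin{proof} The first claim follows from \eqref{sum}. For the second, sum
$m_lP_l/m_i$, respectively $m_lQ_l/m_i$, over the indicated bodies $l$. The
terms internal to this set cancel. The remaining terms have
$\rho_{lj}\le\rho_i$, and $i$ is the only member of $T$ in the set.
\end{proof}

\begin{definition} {\rm (Tight triples)} Three bodies form a {\em tight
triple of strength $F$} if their masses have a common value $\mu$ and
$\mu\rho_{ij}\ge F$ for each pair of them.
\end{definition}

\begin{lemma} \label{tight} Suppose that $|Q_i|\le F$ and
$|P_i|\le H<F^3/\mu^2$ for all $i\in B$, and that $T$ contains no tight
triple of strength $F$.
\begin{enumerate}
\item[(a)] We have $|Q_i|<F$ for all $i\in T$.
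\item[(b)] If $|B|\le2$, then $|Q_i|<F$ for all $i\in B$.
\item[(c)] If $B=\{i,j,l\}$ and $|Q_i|=F$, then $T$ is a single body, say
$j$, and $Q_i^2z_{ij}^3\approx Q_l^2z_{lj}^3$.
\end{enumerate}
\end{lemma}

\begin{proof} Note that $\mu\rho\ge F$ implies $\mu\rho^3>H$. (a) If
$i\in T$ has $|Q_i|=F$, then $|T|\ge2$ and $\mu\rho_i\ge F$ by Lemma
\ref{top}. By the first equation in \eqref{approx} the maximum $\rho_i$ is
attained twice, which gives a tight triple. Part (b) follows from
$|Q_i|^3=|m_j|^2|P_i|$ for $B=\{i,j\}$.

(c) By (a), $i\notin T$. If $T=\{j,l\}$, then $\mu\rho_{jl}^3\le H$ by
\eqref{approx}, so $\mu\rho_{jl}<F$. On the other hand $\mu\rho_{ij}\ge F$,
say. Then $\rho_{il}<\rho_{ij}$ and $|P_i|=\mu\rho_{ij}^3>H$, which is
false. So $T=\{j\}$. The formula for $P_i$ gives
$$(|m_l|\rho_{il})^3\le|m_l|^2\max(H,\mu\rho_{ij}^3)
<\max(F,\mu\rho_{ij})^3 .$$
Hence $Q_i=m_jW_{ij}+o(F)$, and likewise $Q_l=m_jW_{lj}+o(F)$. In
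particular $\mu\rho_{ij}=F$. The two terms of $P_i$ must then have equal
values, so $\rho_{il}>\rho_{ij}$ and $w_{ij}\approx w_{lj}$. Finally
$W_{ij}^2z_{ij}^3=1/w_{ij}$.
\end{proof}

\begin{definition} {\rm (Light clusters)} For a light body $i$ let
$\sigma_i=\max_{j\in S}\rho_{ij}$. Two light bodies $i,l$ lie in the same
{\em cluster} if $\rho_{il}>\sigma_i$. The members of a cluster have a
common value $\sigma$ of $\sigma_i$, and we call $d=\sigma^{-2}$ its {\em
distance}.
\end{definition}

The light bodies outside a cluster contribute only $o(\sigma^3)$ and
$o(\sigma)$ to its outer forces $P_i$ and $Q_i$.

\subsection{Five heavy bodies}

Rescale so that $\min\rho_{ij}=1$. We may assume that
$\ell=|\lambda|>1$, and must show that $\prod\rho_{ij}^3\ge\ell^{10}$.
Divide the bodies into classes by the relation $\rho_{ij}\ge\ell$. Some
difference $q_i-q_j$ has value $\ell$, so by the $W$-equations some class
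has more than one member. If the classes contain four pairs we are done.
Otherwise some class is a single body $i$. Then $|p_i|<\ell^3$, and
$|p_j|<\ell^3$ for all $j$ because $|p_i-p_j|=\ell$. By the $Z$-equations
no class has exactly two members, so the sizes are $3,1,1$. One of the two
single bodies has $|p_i|\ge\ell$, and so $\rho_{ij}^3\ge\ell$ for some $j$.
Together with the three pairs in the large class, this gives $\ell^{10}$.

\subsection{The shape of the heavy bodies}

Assume until Section \ref{one} that $2\le|S|\le4$. Normalize so that one
heavy mass is $1$, the $w_j$ with $j\in S$ are integral, and two heavy
bodies are in the standard slice. A {\em column} is a class of bodies under
the relation $\rho_{ij}>1$. Put
$$\Lambda=\max(|\lambda|,|a|),\qquad N=\max(|\lambda|,|b|).$$

\begin{lemma} \label{heavy} Up to relabelling, the heavy bodies are of one
of three types.
\begin{enumerate}
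\item[(A)] They lie in distinct columns, $\Lambda,N\le1$, and they
specialize to a point of $\CC_{|S|}(k)$.
\item[(B)] $S=\{1,2,3,4\}$ and $\rho_{12}=\rho_{13}=\rho_{23}=\rho>1$.
After rescaling, bodies $1,2,3$ specialize to a point of $\CC_3(k_S)$ with
$\lambda=a=0$. Either $\Lambda,N\le1$, or else $|p_4|<\Lambda$ and
$1<\Lambda\le N=|q_i|\le\rho$ for all $i$ in the column of body $1$.
\item[(C)] $S=\{1,2,3,4\}$ and $\rho_{12}=\rho_{34}=\rho>1$. Moreover
$N\le\rho$, $|a|=\rho^3$, $p_i\approx a$ for all $i$, and
$\bar m_1+\bar m_2=\bar m_3+\bar m_4=0$.
\end{enumerate}
In types {\rm (B)} and {\rm (C)} we have $\dim k_S\le2$. In type {\rm (B)}
with $\Lambda,N\le1$ and $\dim k_S=2$, we have $\ol M\ne0$ and
$\bar\lambda,\bar a,\bar b\in k_S$.
\end{lemma}

\begin{proof} Apply \eqref{approx} to the set of all bodies. For $i\in S$
it gives three rules. If $|p_i|=\Lambda$, then $\Lambda\le\rho_i^3$. If
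$|q_i|=N$, then $N\le\rho_i$. If the maximum $\rho_i$ is attained only
once, then $\rho_i^3\le\Lambda$. Note also that at most one body has
$|p_i|<\Lambda$, and that the heavy bodies with $|q_i|<N$ lie in a single
column.

Call a heavy body {\em alone} if $\rho_i=1$. If two are alone, then
$\Lambda,N\le1$. By the third rule all are alone, which is type (A). Suppose
that exactly one, say $l$, is alone. If $\Lambda\le1$ then $N\le1$, since
otherwise $|q_l|=|b|=N$. If $\Lambda>1$, then $|p_l|<\Lambda$, so
$N\ge|\lambda|=\Lambda$. Hence $|q_l|<N$, and $|q_i|=N$ on the other column.
In both cases $\Lambda<\rho_i^3$ and $N\le\rho_i$ for the remaining heavy
bodies. The third rule, \eqref{approx} and Proposition \ref{three}(a) now
give type (B). If no body is alone, there are two pairs and
$\rho_i^3\le\Lambda$ for all $i \in S$. Then $|\lambda|\le
N\le\max\rho_i<\Lambda$, so $p_i\approx a$. Comparing the $Z$-equations
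gives type (C).

In type (C), apply the first form of \eqref{torque} to the column of body
$1$ and divide by $a$. The residue is a relation
$\sum_{i=1,2}\sum_{j=3,4}\pm z_{ij}^{-3/2}=0$. The masses depend on one
parameter, so $\dim k_S\le2$.

In type (B), Proposition \ref{three}(c) shows that
$\bar m_1:\bar m_2:\bar m_3$ is algebraic over the shape of the triple, and
that this shape is constant if $m'=\bar m_1+\bar m_2+\bar m_3$ vanishes.
Apply \eqref{sum} to the column of the triple, which we place at
$\bar w=0$. If $N>1$ it gives $m'=0$, so $\dim k_S\le2$. If
$\Lambda,N\le1$ it gives
\begin{equation} \label{rod}
\bar b\sum_{i\le3}\bar m_iz_i^e
=\bar m_4\sum_{i\le3}\bar m_iz_i^e\,\ol W_{i4},\qquad e=0,1,
\end{equation}
where $\ol W_{i4}=\pm(z_4-z_i)^{-3/2}$. If $m'=0$, the equation with $e=0$
makes $z_4$ constant, so $\dim k_S\le1$. If $m'\ne0$, eliminating $\bar b$
shows that $z_4$ is algebraic over the shape of the triple. So
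$\dim k_S\le2$, and equality forces $\bar m_4/m'$ to be nonconstant, whence
$\ol M\neq0$. In this case \eqref{rod} gives $\bar b\in k_S$, and
\eqref{approx} gives $\bar p_4,\bar q_4\in k_S$. These determine
$\bar\lambda$ and $\bar a$.
\end{proof}

A cluster is {\em far} if $d>1$. For a light body $i$ put
$$\gamma_i=\sum_{j\in S}\bar m_j(\ol Mz_j-\ol D)(z_i-z_j)^{-3/2}.$$

\begin{lemma} \label{far} {\rm (Torque on a far cluster)} Suppose that
$(\ol M,\ol D)\ne0$, and that $B$ is a far cluster of maximal distance. Then
$\sum_{i\in B}m_i\gamma_i=o(\mu)$ for suitable choices of the square roots.
\end{lemma}

\begin{proof} Use the second form of \eqref{torque}, with
$p_j=\kappa(Mz_j-D)$ and $q_j=\kappa\sum_lm_lw_{jl}$. For $i\in B$ and
$j\notin B$ we have $|w_{ij}|=d$ and $|m_jq_j|<|\kappa|d$. So the only terms
which can have value $|\kappa|\mu\sigma$ are the $m_im_jp_jW_{ij}$ with
$j\in S$, and all others are smaller.
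\end{proof}

\subsection{Four heavy bodies}

Let $5$ be the light body and $\sigma=\sigma_5$. Its equations give
$|p_5|\le\sigma^3$ and $|q_5|\le\sigma$, with $|p_5|=\sigma^3$ if the
maximum $\sigma$ is attained only once. If $\dim k_S\ge3$, the type is (A),
and $\bar\lambda\ne0$ by Proposition \ref{four}. Then $\sigma=1$ and (ii)
holds. So by \eqref{trdeg} we may assume that $\dim k_S=2$ and
$z_5\notin k_S$.

Suppose that $\sigma\le1$. By Lemma \ref{heavy}, $\Lambda>1$ would imply
$|p_5|=\Lambda$. So $\Lambda,N\le1$ and the type is (A) or (B). If
$\sigma<1$, then $|w_5|>1$ and $|p_5|,|q_5|<1$, so $\bar\lambda=\bar a=0$.
Lemmas \ref{neutral} and \ref{heavy} give $(\ol M,\ol D)\ne0$. By Lemma
\ref{far} we get $\gamma_5=0$, so $z_5\in k_S$, a contradiction. If
$\sigma=1$, type (A) gives (ii). In type (B) the residue of body $5$ is a
test point of data defined over $k_S$, contrary to Corollary \ref{finite}.

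Suppose that $\sigma>1$, so that body $5$ is in the column of a heavy body.
If that body is alone, then $\Lambda\ge\sigma^3>1$, so it is body $4$ in
type (B). The residue of \eqref{la} for the pair $5,4$ is
$$\sum_{j\le3}\bar m_j(z_5-z_j)^{-3/2}=\sum_{j\le3}\bar m_j(z_4-z_j)^{-3/2},$$
which forces $z_5\in k_S$. If body $5$ is in the column of a pair in type
(C), then $|p_5|=\rho^3$ forces $\sigma=\rho$. If it is in the column of the
triple in type (B), then $\Lambda\le\max(1,|q_5|)<\sigma^3$, so
$\sigma\le\rho$. Here $\sigma<\rho$ is impossible, since the $Z$-equation
would give $\sum_{j\le3}\bar m_j(z_5-z_j)^{-1/2}=0$. So in both types
$\sigma=\rho$. After rescaling, body $5$ specializes to a test point of a
point of $\CC_2(k_S)$ or $\CC_3(k_S)$, contrary to Corollary \ref{finite}.

\subsection{Two or three heavy bodies}

Now the type is (A), and the residual heavy configuration is defined over
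$k_S$. Let
$$\Phi(z,w)=\bar\lambda w+\bar b-\sum_{j\in S}\bar m_j(z-z_j)^{-3/2}
(w-\bar w_j)^{-1/2}.$$

\begin{lemma} \label{cluster} Let $B$ be a cluster with $d\le1$ or
$\bar\lambda\ne0$, and put $F=\max(\sigma,d)$. Either $B$ is a tight triple
of strength $F$, or $d=1$ and the $z_i$, $i\in B$, have transcendence degree
at most $\min(1,|B|-1)$ over $k_S$. If $|B|\le2$, then $|Q_i|<1$ on $B$.
\end{lemma}

\begin{proof} We have $|P_i|\le F^3$ and $|Q_i|\le F$, so Lemma \ref{tight}
applies unless $B$ is a tight triple. If $d\ne1$, then $Q_i$ has a single
largest term, of value $F$, contrary to part (a) of that lemma. So $d=1$
and $\ol Q_i=\Phi(z_i,\bar w)$, where $\bar w$ is the common residue of the
$w_i$. If $B$ is a single body, its residue is a test point and
$z_i\in k_S$. If all $\ol Q_i$ vanish, the $z_i$ are algebraic over
$k_S(\bar w)$. Otherwise we are in case (c) of Lemma \ref{tight}. By Lemma
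\ref{top} the residue of body $j$ is a test point, so $z_j,\bar w\in k_S$.
Then $\Phi(z_i,\bar w)^2z_{ij}^3=\Phi(z_l,\bar w)^2z_{lj}^3$ is a nontrivial
relation, because the left side has poles in $z_i$.
\end{proof}

{\em Three heavy bodies.} Suppose that $\bar\lambda\ne0$. If the light
bodies $4,5$ lie in different clusters, Lemma \ref{cluster} gives (ii). If
they lie in the same cluster, then $z_4,z_5$ are algebraic over
$k_S(\bar w)$. By \eqref{trdeg}, $\dim k_S=2$ and $\bar w\notin k_S$. This
is (iii).

Suppose that $\bar\lambda=0$. Proposition \ref{three} and \eqref{trdeg}
show that $\dim k_S=1$, that $z_4,z_5$ are independent over $k_S$, and that
$(\ol M,\ol D)\ne0$. By Lemma \ref{cluster} both light bodies are far. By
Lemma \ref{far} they form one cluster, and $m_4\gamma_4+m_5\gamma_5=o(\mu)$.
If $|\kappa|>\sigma^3$, then \eqref{sum} gives
$\sum_{i=4,5}m_i(Mz_i-D)=o(\mu)$, and we obtain the relation
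$$\gamma_4(\ol Mz_5-\ol D)=\gamma_5(\ol Mz_4-\ol D).$$
If $|\kappa|\le\sigma^3$, then $|P_i|\le\sigma^3$, so $|Q_i|<\sigma$ as in
Lemma \ref{tight}(b). Also $|q_4-q_5|\le|\kappa|\rho_{45}^{-2}<\sigma$.
Subtracting $Q_5$ from $Q_4$ gives
\begin{equation} \label{equal}
\sum_{j\in S}\bar m_j(z_4-z_j)^{-3/2}=\sum_{j\in S}\bar m_j(z_5-z_j)^{-3/2}.
\end{equation}
Both relations contradict independence.

{\em Two heavy bodies.} Here $\bar\lambda=\ol M$, $(\ol M,\ol D)\ne0$ and
$|\kappa|=\Lambda=1$, so $|M|=|\lambda|\le1$. By \eqref{trdeg} the
coordinates $z_3,z_4,z_5$ of the light bodies have transcendence degree at
least two over $k_S$, and they are independent if $\bar\lambda=0$. We claim
that the light bodies form one cluster, which is a tight triple of strength
$$F=\max(\sigma,|q_3|,|q_4|,|q_5|).$$

If $\bar\lambda\ne0$, or if some cluster is not far, this follows from
Lemma \ref{cluster}. Otherwise $\bar\lambda=0$, all clusters are far, and
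$P_i\approx a$ is a unit on each of them. So no cluster is a single body,
and there is only one cluster. By \eqref{sum} and Lemma \ref{far},
$\sum m_i$ and $\sum m_i\gamma_i$ are $o(\mu)$. Since no relation
$\gamma_i=\gamma_l$ holds, all three masses have value $\mu$. The three
$\rho_{il}$ are equal: if one were larger than the others, we would have
$\mu\rho_{il}^3=1$, and the third body would have $|P|<1$. Their common
value $\rho$ satisfies $\mu\rho^3\ge1$. Thus
$|q_4-q_5|<\rho^{-2}\le\mu\rho$, and $|Q_i|\le\mu\rho$. Since \eqref{equal}
fails, subtracting $Q_5$ from $Q_4$ gives $\sigma\le\mu\rho$. It follows
that $|q_i|\le\mu\rho$, which proves the claim.

The claim gives
$$g\le|\lambda|^{14}\max(1,d)^9F^{-9}\mu^{3/5}.$$
If $d\le1$, then $F\ge1$. If $|\lambda|d>1$, then $F\ge|\lambda|d$. If
$d>1$ and $|\lambda|d\le1$, then $F\ge d^{-1/2}$ and
$|\lambda|^{14}d^{27/2}\le1$. In each case $g\le\mu^{3/5}<1$, so (i) holds.

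\subsection{One heavy body} \label{one}

By \eqref{trdeg} the $z$-shape is now generic. Normalize $m_1=1$,
$z_1=w_1=0$, and rescale $w$ so that $\kappa=1$. Then $|\lambda|=|M|=1$,
$p_i\approx z_i$ and $q_i=\sum_jm_jw_{ij}$. Call a cluster {\em admissible}
if its distance is maximal, or if all distances are at most $1$. For an
admissible cluster put $F=\max(\sigma,d)\ge1$. Its outer forces satisfy
\begin{equation} \label{kepler}
|P_i|\le F^3,\qquad Q_i=w_i(1-u_{1i})+o(F).
\end{equation}
After division by a common element of value $F$, the residue of $Q_i$ is
$c_0+c_1z_i^{-3/2}$, where $(c_0,c_1)\ne0$ does not depend on $i$. Both
coefficients are nonzero exactly when $d=1$. By genericity, at most one
body of the cluster has $|Q_i|<F$; if one does, then $d=1$ and
$\bar u_{1i}=1$.

By Lemma \ref{tight}(b), an admissible cluster with at most two members is
therefore a single body with $d=1$ and $\bar u_{1i}=1$. If all admissible
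clusters are of this kind, then all clusters are admissible and (ii) holds.
So let $B$ be an admissible cluster with at least three members.

\begin{lemma} $B$ contains a tight triple of strength $F$.
\end{lemma}

\begin{proof} Suppose not. By Lemma \ref{tight}(a) the top of $B$ is a
single body $j$, with $F=1$ and $\bar u_{1j}=1$. For the other members,
$\ol Q_i=\bar w_j(1-(z_j/z_i)^{3/2})$. By genericity no two of them satisfy
\begin{equation} \label{two} Q_i^2z_{ij}^3\approx Q_l^2z_{lj}^3 .
\end{equation}
Fix $i\in B-\{j\}$, put $\tau=\rho_{ij}$, and let $B'$ consist of $i$ and
the bodies $l$ with $\rho_{il}>\tau$. Put $F'=\max(1,\mu\tau)$ and
$H'=\max(1,\mu\tau^3)$. The outer forces of $B'$ are
$$P_l'=P_l-m_jZ_{lj}+o(H'),\qquad Q_l'=Q_l-m_jW_{lj}+o(F').$$
We have $H'\le F'^3/\mu^2$, and all masses in $B'$ have value less than
$\mu$. So by Lemma \ref{tight}(a), $|Q_l'|<F'$ on the top of $B'$. This
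forces $\mu\tau=1$ and $Q_l\approx m_jW_{lj}$ there. As \eqref{two} fails,
the top of $B'$ is a single body. But $|P_l'|=H'$ for all $l\in B'$, which
contradicts Lemma \ref{top}.
\end{proof}

Label the tight triple $2,3,4$, and from now on let $\mu$ be the value of
its masses. If $5\in B$ and $|m_5|\rho_{5i}^3\ge1$ for $i=2,3,4$, then
$$g\le d^6F^{-9}\mu^{3/5}|m_5|^{1/5}<1,$$
and (i) holds. We show that the remaining case is impossible.

If $5\in B$, then in this case $|m_5|\rho_{5i}^3<1$ for every $i$ in the
triple. Indeed, suppose that $|m_5|\rho_{5i}^3<1\le|m_5|\rho_{5l}^3$. Then
$\rho_{5l}>\rho_{5i}=\rho_{il}\ge F/\mu$, so $|m_5|<\mu$ and the triple is
the top of $B$. By \eqref{approx} its three values of $\rho$ are equal.
Hence $|P_5|=\mu\rho_{5l}^3>F^3$, which is false.

So, whether or not $5\in B$, the outer forces of the triple satisfy
\eqref{kepler}. Its $Z$-equations show that
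$\rho_{23}=\rho_{24}=\rho_{34}=:\rho$, and that to leading order $m_i$ is
proportional to $Z_{jl}$, where $(i,j,l)$ is a cyclic permutation of
$(2,3,4)$. Since $|w_{ij}P_i|\le\mu^2F<F$, the identities \eqref{sum} show
that to leading order $m_iQ_i$ is proportional to $z_{jl}$. Thus all
$|Q_i|=F$, and $Q_i$ is proportional to $r_{jl}^3$. From $\sum w_{jl}=0$ we
get
$$\sum_{i=2,3,4}(c_0+c_1z_i^{-3/2})^{2/3}/z_{jl}=0 .$$
By genericity this fails, for every choice of roots, if $c_0=0$ or $c_1=0$.
So $d=1$. Normalize $z_2=1$ and let $k'$ be the algebraic closure of
$\C(z_3,z_4)$, so that $z_5\notin k'$. The equation shows that
$c_1/c_0\in k'$. Hence the common residue $\bar w$ of $w_2,w_3,w_4$, the
residual shape of the triple and its mass ratios are all defined over $k'$.

By \eqref{pair}, body $5$ satisfies
\begin{equation} \label{last}
\sum_{i=2,3,4}m_i\psi_{5i}(z_5w_i-z_iw_5)=0 .
\end{equation}
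If $5\notin B$, then $\{5\}$ is an admissible cluster, so
$\bar w_5=\omega/z_5$ with $\omega^3=1$. The residue of \eqref{last} is then
an algebraic function of $z_5$ over $k'$, with a pole at each $z_i$ for
which $z_i\bar w\ne\omega$. So $z_5\in k'$, a contradiction. If $5\in B$,
then \eqref{last} shows that the $\rho_{5i}$ have a common value, which is
at most $\rho$. If it is less than $\rho$, we get
$\sum(m_i/m_2)(z_5-z_i)^{-1/2}=o(1)$, and again $z_5\in k'$. If it equals
$\rho$, rescale the triple and its masses to unit size. Body $5$
specializes to a test point of the triple, with $\lambda=a=0$ and
$b=c\,(1-(z_5\bar w)^{-3/2})$. The constant $c$ also appears in the
$W$-equations of the triple, so it lies in $k'$. This contradicts Corollary
\ref{finite}, and completes the proof of Theorem \ref{local}. \qed

\section{Global argument} \label{global}

It remains to combine the local analysis with a degree argument on a curve.
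We first treat light pairs.

\begin{lemma} \label{lightpair} In case {\rm (iii)} of Theorem \ref{local},
suppose that the heavy bodies do not specialize to a flat Lagrange
triangle. Then $\partial E/\partial(z,w,m)$ has rank at least seven.
\end{lemma}

\begin{proof} By Proposition \ref{three}, $\kappa$ is a unit and the heavy
bodies specialize to a nondegenerate point. For $i=4,5$ we have
$\Phi(z_i,\bar w)=0$. Since $\bar w\notin k_S$, the point $(z_i,\bar w)$ is
not a test point. Hence $P_4=m_5Z_{45}$ and $P_5=m_4Z_{54}$ are units.

We claim that $\Phi_z(z_i,\bar w)\ne0$. Take an auxiliary valuation of $k$,
trivial on $k_S$, for which $\bar w$ is not integral. As
$\bar\lambda\ne0$, the equation $\Phi=0$ forces $z_i$ to specialize to some
$z_j$ with $j\in S$. The $j$-th term of $\Phi_z$ is then strictly the
largest, which proves the claim.

Return to the original valuation. Differentiate $E$ with respect to the
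positions of the heavy bodies, and along the four vector fields
$$m_5\,\partial/\partial m_5,\quad m_4\,\partial/\partial m_4,\quad
\partial/\partial z_4,\quad\partial/\partial z_5 .$$
All entries are integral, and the derivatives of $E_1,E_2,E_3$ along these
four fields have residue zero. The block of the heavy bodies has residual
rank three. The block of the two $Z$-equations and two $W$-equations of the
light bodies is residually triangular. Its diagonal entries are $\ol P_4$,
$\ol P_5$, $-\Phi_z(z_4,\bar w)$ and $-\Phi_z(z_5,\bar w)$, so it has rank
four.
\end{proof}

We quote two known results. First, collinear physical central
configurations are nondegenerate \cite{pacella,mo:lect}. Second, for masses
outside a proper algebraic subset there are only finitely many points of
$\CC_n$ with $\lambda\ne0$ \cite[Theorem 1]{ll:gen}; for $n=5$ this is due
to Albouy-Kaloshin \cite{ak}.

\begin{proof}[Proof of Theorem \ref{main}] Suppose that the theorem is
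false. Then the Zariski closure of the set of degenerate physical points has
an irreducible component $V$ which dominates $\P^{n-1}$. It contains no
nondegenerate point. By the two quoted results, it is a non-collinear family
of dimension $n-1$. For $n\le4$ this contradicts Propositions \ref{three}
and \ref{four}, the case $n=2$ being trivial. So let $n=5$.

Let $k_0\subset\C(V)$ be the field generated by the $z$-shape, and let
$e\le3$ be its transcendence degree. The image in $\P^4$ of a component of
the geometric generic fiber of the $z$-shape on $V$ is a variety of dimension
$4-e$ over the algebraic closure of $k_0$. Intersect its closure with $3-e$
hyperplanes whose coefficients are independent transcendentals. Let $k$ be
the algebraic closure of the field generated by $k_0$ and these
coefficients. We obtain a projective curve over $k$, and we let $C$ be a
smooth projective model of a component of its preimage in the fiber. The
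generic point of $C$ is a generic point of $V$, and has $z_i\in k$.

Each point of $C$ defines a valuation as in Theorem \ref{local}. At some of
these points there is a light body, since a projective curve meets every
coordinate hyperplane. At any such point the residual masses have
transcendence degree at least $3-e$ over $k_0$, because the generic
hyperplanes have no common point on a $k_0$-variety of smaller dimension.
So \eqref{trdeg} holds.

Case (ii) of Theorem \ref{local} cannot occur, by Theorem \ref{massless}.
In case (iii), Lemmas \ref{lightpair} and \ref{sard} show that the heavy
bodies would have to specialize to a flat Lagrange triangle. The valuation
is trivial on $k_0$, so $z_{31}/z_{21}$ would be a constant
$e^{\pm i\pi/3}$ on $V$. Physical points are dense in $V$, so
$w_{31}/w_{21}$ would be the complex conjugate constant. But the two ratios
are equal for a flat triangle. So case (iii) cannot occur either.

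It follows that $g\le1$ at every point of $C$, and $g<1$ at some point.
Now $g^5$ is the value of
$$G=\lambda^{50}M^{20}\prod_{i<j}r_{ij}^{15}\prod_im_i^{-14}.$$
Since $\lambda$ has degree one in the masses and degree $-3$ in the
distances, $G$ is a well-defined nonzero rational function on $V$, and
hence on $C$. It has a zero and no pole, which is impossible.
\end{proof}

\begin{remark} {\rm (More bodies)} Curves with constant $z$-shape exist for
every $n$, since a family has dimension at least $n-1$ and the $z$-shapes
form a space of dimension $n-2$. The proof of Theorem \ref{local}, however,
relies on there being at most four light bodies, and on the description of
the smaller families in Section \ref{small}. We have no analog of it for
$n\ge6$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{al:pal} A. Albouy, Open problem 1: Are Palmore's ``ignored
estimates'' on the number of planar central configurations correct?, {\em
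Qual. Theory Dyn. Syst.} 14 (2015), 403--406.

\bibitem{ak} A. Albouy and V. Kaloshin, Finiteness of central
configurations of five bodies in the plane, {\em Ann. of Math.} 176 (2012),
535--588.

\bibitem{ct} Z. Chen and Z. Tong, Finiteness of planar central
configurations of five bodies for all positive masses: On Smale's sixth
problem, arXiv:2610.16107.

\bibitem{dz} O. Dziobek, \"Uber einen merkw\"urdigen Fall des
Vielk\"orperproblems, {\em Astron. Nachr.} 152 (1900), 33--46.

\bibitem{hm} M. Hampton and R. Moeckel, Finiteness of relative equilibria
of the four-body problem, {\em Invent. Math.} 163 (2006), 289--312.

\bibitem{jl} A. N. Jensen and A. Leykin, Smale's 6th problem for generic
masses, {\em Journal of Experimental Mathematics} 1 (2025).

\bibitem{ll:five} K. Liu and Y. Liu, Finiteness of planar central
configurations of five bodies with positive masses, arXiv:2610.28168.

\bibitem{ll:gen} K. Liu and Y. Liu, Generic finiteness of planar central
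configurations in the Newtonian $N$-body problem, arXiv:2612.21783.

\bibitem{mz} M. Moczurad and P. Zgliczy\'nski, Central configurations in
planar $n$-body problem with equal masses for $n=5,6,7$, {\em Celestial
Mech. Dynam. Astronom.} 131 (2019).

\bibitem{mo:dz} R. Moeckel, Generic finiteness for Dziobek configurations,
{\em Trans. Amer. Math. Soc.} 353 (2001), 4673--4686.

\bibitem{mo:lect} R. Moeckel, {\em Lectures on central configurations},
Centre de Recerca Matem\`atica, 2014.

\bibitem{pacella} F. Pacella, Central configurations of the $N$-body
problem via equivariant Morse theory, {\em Arch. Rational Mech. Anal.} 97
(1987), 59--74.

\bibitem{pal:1} J. I. Palmore, Classifying relative equilibria. I, {\em
Bull. Amer. Math. Soc.} 79 (1973), 904--908.

\bibitem{pal:2} J. I. Palmore, Classifying relative equilibria. II, {\em
Bull. Amer. Math. Soc.} 81 (1975), 489--491.

\bibitem{sm:top} S. Smale, Topology and mechanics. II. The planar $n$-body
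problem, {\em Invent. Math.} 11 (1970), 45--64.

\bibitem{sm:prob} S. Smale, Problems on the nature of relative equilibria
in celestial mechanics, in {\em Manifolds--Amsterdam 1970}, Lecture Notes
in Math. 197, Springer, 1971, 194--198.

\bibitem{sm:next} S. Smale, Mathematical problems for the next century,
{\em Math. Intelligencer} 20 (1998), no. 2, 7--15.

\bibitem{tomar} T. S. Tomar, Smale's sixth problem for five bodies in the
plane, with a proof formalized in Lean, arXiv:2610.13100.

\bibitem{xia} Z. Xia, Central configurations with many small masses, {\em
J. Differential Equations} 91 (1991), 168--179.

\end{thebibliography}

\end{document}
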